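\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\PGL}{\operatorname{PGL}}
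\newcommand{\ol}{\overline}

\begin{document}

\title[Rank two bundles on $\PP^3$]{Universality of the moduli space of
stable rank two bundles on $\PP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Stable vector bundles of rank two on projective three-space are
parametrized by a moduli scheme. We show that, up to nilpotents and
affine factors, every scheme of finite type over $\ZZ[1/2]$ is locally an
open subscheme of it. Hence its components have all stable birational
types over $\ol{\QQ}$, and for each odd prime $p$ there are components
that exist only in characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $e\in\{0,-1\}$. A vector bundle $E$ of rank two on $\PP^3$ with
$c_1(E)=e$ is stable exactly when $H^0(E)=0$. Let $M(e,c)$ be the moduli
scheme over $\ZZ[1/2]$ of the stable rank two bundles with $c_1=e$ and
$c_2=c$, see \cite{H1,M}. Let $\Hilb$ be the Hilbert scheme of $\PP^3$.
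All schemes and stacks in this article are over $\ZZ[1/2]$, and $k$ always
denotes an algebraically closed field of characteristic different from
two.

We call two pointed schemes $(Y,y)$ and $(Y',y')$ \emph{stably equivalent}
if some scheme is open both in $Y\times\Af^a$ and in $Y'\times\Af^b$, for
suitable $a$ and $b$, and has a point lying over $y$ and $y'$. Taking fibre
products shows that this is an equivalence relation. It preserves
singularity types in the sense of Vakil \cite{V}, and also the stable
birational types of the components through the point.

The description of the spaces $M(e,c)$ is a problem that goes back to
\cite{H1,H2}. Two basic questions are whether their components are
rational, or at least unirational, and whether every stable rank two bundle
in positive characteristic lifts to characteristic zero. Our main result
implies that both answers are negative.

\begin{theorem}\label{main}
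Let $Y$ be a scheme of finite type over $\ZZ[1/2]$, let $y\in Y$, and let
$e\in\{0,-1\}$. Then there are integers $a,b,c$, an open subscheme
$V\subset Y\times\Af^a$ whose image contains $y$, an open subscheme
$U\subset M(e,c)\times\Af^b$, and a surjective closed immersion $V\to U$.
In particular, $(Y_{\rm red},y)$ is stably equivalent to a point of
$M(e,c)_{\rm red}$.
\end{theorem}

Thus every reduced singularity type over $\ZZ[1/2]$ occurs on the reduced
moduli spaces. The consequences for birational types, for lifting and for
nonreduced components are drawn in Examples \ref{ex:bir}, \ref{ex:lift} and
\ref{ex:nil}. We do not determine the nilpotents of $U$, and we do not treat
characteristic two (see Remark \ref{rem:open}).

The proof starts from an idea of Wakefield and Yoshinaga \cite{WY}. They
recover a hyperplane arrangement from its Jacobian scheme, a subscheme of
codimension two, by cutting this scheme with a variable hyperplane. The
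degree of the intersection is a sum of local terms, and it is largest
exactly for the members of the arrangement. We store an arrangement of
planes in a curve $X\subset\PP^3$ from which it is recovered by the same
test. The curve is designed so that the test also applies to every small
deformation of $X$. Its planes persist because they contain subcurves of
very large degree. Their incidences persist because a certain sum of local
terms is largest exactly when seven branches pass through one point. By
Mn\"ev's theorem, in the form of Lafforgue \cite{L} and Lee and Vakil
\cite{LV}, arrangements are universal, so it remains to pass from $X$ to a
bundle of rank two. This step loses no information, not even nilpotents.

\begin{theorem}\label{transfer}
Let $X\subset\PP^3_k$ be a locally Cohen--Macaulay curve and let
$e\in\{0,-1\}$. Then there is a stable vector bundle $E$ of rank two on
$\PP^3_k$ with $c_1(E)=e$ such that $(\Hilb,[X])$ is stably equivalent to
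$(M(e,c_2(E)),[E])$.
\end{theorem}

The Serre correspondence produces a rank two bundle from $X$ only when $X$
is subcanonical, and our curves are not even local complete intersections.
(For comparisons of $\Hilb$ with moduli of rank two \emph{reflexive}
sheaves, see Kleppe \cite{K}.) We pass instead to a symplectic bundle of
large rank, and lower the rank two at a time by self-dual monads
\cite{BH}. For a split bundle of rank four this operation gives the
generalized null correlation bundles. Ein \cite{E} proved that these fill
out components of $M(e,c)$, and Lemma \ref{lem:reduce} extends his result.

Ein also deduced that the number of components is unbounded. Kytmanov,
A.~Tikhomirov and S.~Tikhomirov \cite{KTT} proved that his components are
stably rational, and rational in a wide range. The moduli spaces of
instanton bundles are smooth \cite{JV}, while singular points of $M(e,c)$
are studied in \cite{AO}. We know of no earlier example of a component that
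is not unirational, or of one that is confined to an odd characteristic.
Universality theorems are known for other moduli spaces. Vakil \cite{V}
treats, among others, stable torsion free sheaves of rank one on projective
spaces of larger dimension, Payne \cite{P} treats rank three toric bundles
on varying toric varieties, and Jelisiejew \cite{J} treats Hilbert schemes
of points, up to retraction. In Theorem \ref{main} the variety is $\PP^3$
and the sheaves are locally free of rank two.

\section{Curve singularities with seven branches}

This section shows that seven general branches through a point cannot be
pulled apart while their union stays flat.

We use the following classical fact \cite[Proposition 1]{EGH}.
\begin{itemize}
\item[$(*)$] A set of at most $2j+1$ points of $\PP^2$ imposes independent
conditions on curves of degree $j$, unless $j+2$ of the points are
collinear.
\end{itemize}
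Seven points of $\PP^2_k$ are \emph{in general position} if no three lie on
a line and no six lie on a conic. By $(*)$, any $m$ of them then impose
$\min\{m,\binom{j+2}{2}\}$ conditions on curves of degree $j$. Consider $m$
lines through the origin of $\Af^3$ having these points as directions. The
colength of the coordinate ring of their union in its normalization is
$$
\delta(m)=\sum_{j\geq0}\max\Bigl\{m-\binom{j+2}{2},0\Bigr\}.
$$
For $m=2,3,4,5,6,7$ this number is $1,2,4,6,8,11$.

\begin{lemma}\label{lem:lines}
Consider seven lines in $\Af^3_k$ whose directions are in general position.
For each singular point $q$ of their union, let $m_q$ be the number of
lines through $q$. If the seven lines have no common point, then
$\sum_q\delta(m_q)\leq10$.
\end{lemma}

\begin{proof}
Three of the lines that meet pairwise have a common point, since otherwise
they would be coplanar and their directions collinear. We define a graph
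$G$ whose vertices are the seven lines. For each $q$ we put on the lines
through $q$ a single edge if $m_q=2$, and a complete bipartite graph
$K_{2,m_q-2}$ if $3\leq m_q\leq6$. Then $G$ has $\sum_q\delta(m_q)$ edges,
and by the first remark it has no triangle.

Suppose that $G$ has at least $11$ edges. Let $v$ be a vertex of maximal
degree $\Delta$, so that $\Delta\geq4$. No two neighbours of $v$ are
adjacent. Hence every edge has an endpoint among the other $7-\Delta$
vertices, and $11\leq\Delta(7-\Delta)$. Thus $\Delta=4$. Let $v',v''$ be the
two vertices different from $v$ and not adjacent to it. If $v'$ and $v''$
were adjacent, they would have no common neighbour, and $G$ would have at
most $4+4+1$ edges. So $G$ is $K_{3,4}$ with at most one edge removed, and
it contains a $K_{3,3}$.

We obtain lines $a_1,a_2,a_3,b_1,b_2,b_3$ such that every $a_i$ meets every
$b_j$. Suppose two of the $a_i$ meet at a point $q$. By the first remark,
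every $b_j$ passes through $q$, and then so does the third $a_i$. Thus
$m_q=6$, and there are only $8$ edges among these six vertices, which is
impossible. Therefore the $a_i$ are pairwise skew in $\PP^3$. They lie on a
smooth quadric, and this quadric contains the $b_j$. Its section by the
plane at infinity is a conic through six of the directions, a
contradiction.
\end{proof}

Let $z_1,\ldots,z_7\in k^2\subset\PP^2_k$ be in general position. Let
$\mu_1,\ldots,\mu_7$ be the monomials $1,x,y,x^2,xy,y^2$ together with a
cubic monomial, chosen so that the matrix $(\mu_a(z_i))$ is invertible. Put
$e_a=\deg\mu_a$, and note that $\sum e_a=11$.

Let $(R,\mathfrak m)$ be a complete noetherian local ring with residue
field $k$. We consider seven branches $(x,y)=u_i(w)$, where
$$
u_i\in R[[w]]^2,\qquad u_i\equiv z_iw \bmod(\mathfrak m,w^2).
$$
For a polynomial $\mu$ in $x,y$ we write
$\mu(u)=(\mu(u_1),\ldots,\mu(u_7))\in R[[w]]^7$. The ring of the union of
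the branches is the image $B$ of $R[[w,x,y]]$ in $R[[w]]^7$. It is spanned
over $R[[w]]$ by the elements $\mu(u)$, where $\mu$ runs through the
monomials.

\begin{lemma}\label{lem:seven}
In this situation the following statements hold.
\begin{enumerate}
\item If $u_i(0)=0$ for all $i$, then $\mu_1(u),\ldots,\mu_7(u)$ is a basis
of $B$ over $R[[w]]$, and $R[[w]]^7/B$ is a free $R$-module of rank $11$.
\item If $R$ is a discrete valuation ring and $B\otimes_Rk\to k[[w]]^7$ is
injective, then $u_1(w_0)=\cdots=u_7(w_0)$ for some $w_0\in\mathfrak m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The elements $w^{-e_a}\mu_a(u)$ form a basis of $R[[w]]^7$, because
$(\mu_a(z_i))$ is invertible. So the span of the $\mu_a(u)$ contains
$w^3R[[w]]^7$, and with it $\mu(u)$ for every monomial $\mu$ of degree at
least three. The remaining monomials are among the $\mu_a$. Both assertions
follow.

(2) After exchanging $x$ and $y$ if necessary, the first coordinates of
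$z_1$ and $z_2$ differ. By Hensel's lemma, the first coordinates of
$u_1(w_0)$ and $u_2(w_0)$ agree for some $w_0\in\mathfrak m$. We translate
the coordinates so that $w_0=0$ and $u_1(0)=0$. Assume that not all
$u_i(0)$ vanish, and let $\tau\in\mathfrak m$ generate the ideal of their
coordinates. The series $\tilde u_i(w)=\tau^{-1}u_i(\tau w)$ have
coefficients in $R$, and modulo $\mathfrak m$ they become
$$
\ell_i(w)=v_i+z_iw .
$$
Here $v_1=0$, the first coordinate of $v_2$ is zero, and some $v_i$ is not
zero. The graphs of the $\ell_i$ are seven lines in $\Af^3_k$. The first
two can meet only at the origin, so the seven lines have no common point.

By hypothesis $B\otimes k$ is the ring of the union of the branches over
$k$. By (1) and Nakayama's lemma, the $\mu_a(u)$ generate $B$ over
$R[[w]]$. For a monomial $\mu$ of degree $j$ we can thus write
$\mu(u)=\sum g_a\mu_a(u)$ with $g_a\in R[[w]]$, and then
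$$
\mu(\tilde u)=\sum_a G_a\,\mu_a(\tilde u),\qquad
G_a=\tau^{e_a-j}g_a(\tau w)\in R[[w]][1/\tau].
$$
The polynomial $\det(\mu_a(\ell_i))\in k[w]$ has degree $11$, with leading
coefficient $\det(\mu_a(z_i))$. In particular the $\mu_a(\ell)$ are
linearly independent over $k[[w]]$. It follows that $G_a\in R[[w]]$, for
otherwise we could clear denominators minimally and reduce modulo
$\mathfrak m$ to get a relation. The coefficients of $G_a$ tend to zero, so
$G_a$ reduces to a polynomial.

Consequently the coordinate ring of the union of the seven lines is
$\bigoplus_ak[w]\,\mu_a(\ell)\subset k[w]^7$. Its colength is the degree of
the determinant, namely $11$. This colength is also $\sum_q\delta(m_q)$,
which contradicts Lemma \ref{lem:lines}.
\end{proof}

\section{Reconstruction of an arrangement from a deformed curve}

Fix $(Y,y)$ as in Theorem \ref{main}, and let $k$ be an algebraic closure
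of the residue field of $y$. In this section we construct the curve $X$ and
determine its deformations.

Given subsets $A_1,\ldots,A_h$ of $\{1,\ldots,N\}$, let $\Lambda$ be the
scheme parametrizing distinct planes $H_1,\ldots,H_N$ and distinct points
$p_1,\ldots,p_h$ in $\PP^3$ such that $p_j\in H_i$ for $i\in A_j$.

\begin{lemma}\label{lem:config}
There are distinct subsets $A_j$, each with seven elements, such that
$(Y,y)$ is stably equivalent to a $k$-point of $\Lambda$.
\end{lemma}

\begin{proof}
We use Mn\"ev's theorem in the following form \cite[Th\'eor\`eme I.14]{L},
\cite[Theorem 1.3 and \S2.1]{LV}. Some open subscheme of $Y\times\Af^s$,
whose image contains $y$, is isomorphic to a scheme of configurations of
distinct points in $\PP^2$, with the first four in standard position, with
certain triples required to be collinear, and subject to open conditions.
We drop the open conditions. We also drop the normalization of the first
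four points, which multiplies the scheme by the open subset $\PGL_3$ of
$\PP^8$. Thus $(Y,y)$ is stably equivalent to a $k$-point $(P_i)$ of the
scheme of tuples of distinct points of $\PP^2$ in which the triples from a
list $T$ are collinear. The points $P_1,P_2,P_3$ form a triangle.

For each $i\geq4$ choose two sides of the triangle that miss $P_i$. A
general line through $P_i$ meets them in new points $Q_i,Q_i'$. We add
these points to the configuration. We add to $T$ the triples which say that
$Q_i$ and $Q'_i$ lie on their sides, and the triple $(Q_i,Q_i',P_i)$. Near
the given configuration this adds one free parameter for each $i$, since
$Q_i$ moves on a line and determines $Q_i'$.

Now let the points vary in the dual space of $\PP^3$ instead of $\PP^2$.
The new triples force all points, scheme theoretically, to lie in the span
of $P_1,P_2,P_3$. So locally we add only the three parameters of this span.
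We have arrived at a scheme of arrangements of distinct planes in $\PP^3$,
in which the three planes of each triple in $T$ share a line.

For each triple in $T$ mark two points on the common line, all marked
points being distinct. Three distinct planes through two distinct points
share a line, and this remains true over any base. So the condition on the
triple can be replaced by the incidences with its two points. Finally add
four new general planes through each marked point. Each of these steps
replaces the parameter scheme by an open subset of a projective bundle over
it. The result is a scheme $\Lambda$ as required.
\end{proof}

Let $d_0\geq20$ be a large integer and put $d_i=20^{N-i}d_0$. Then
\begin{equation}\label{eq:deg}
d_i\geq20,\qquad d_i+d_{i+1}+\cdots+d_N<\tfrac{20}{19}\,d_i .
\end{equation}
Let $W$ be the scheme parametrizing a point $(H_i,p_j)$ of $\Lambda$
together with curves $C_i\subset H_i$ of degree $d_i$, such that
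$p_j\in C_i$ for $i\in A_j$ and the following conditions hold on geometric
fibres.
\begin{enumerate}
\item[(a)] Each $C_i$ is smooth.
\item[(b)] For each $j$, the tangent directions at $p_j$ of the seven
curves $C_i$ with $i\in A_j$ are in general position.
\item[(c)] For $i\neq i'$, the curves $C_i$ and $C_{i'}$ meet only in the
points $p_j$ with $i,i'\in A_j$.
\end{enumerate}
These conditions are open. For (c) this is because, by (b), the scheme
$C_i\cap C_{i'}$ coincides with $p_j$ near each such point $p_j$.

\begin{lemma}\label{lem:W}
For $d_0\gg0$, a neighbourhood of some $k$-point of $W$ is isomorphic to an
open subscheme of $Y\times\Af^a$, and this point lies over $y$. The unions
$X=\bigcup C_i$ form a flat family over $W$, so that we have a morphism
$\iota\colon W\to\Hilb$.
\end{lemma}

\begin{proof}
For $d_0\geq h$ the marked points impose independent conditions on each
$C_i$. Hence $W$ is open in a product of projective bundles over $\Lambda$.
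We check that its fibre over the point of Lemma \ref{lem:config} is not
empty.

At $p_j$, the seven planes define seven distinct lines in the plane of
tangent directions. Choose successively a point on each line, off the other
six lines and off the lines and conics spanned by the earlier points. These
conics are irreducible, so this is possible, and we get seven directions in
general position. For $d_0\gg0$, the curves of degree $d_i$ in $H_i$ with
the prescribed points and tangent directions have no other base points.
They separate first order jets away from these points, and a general member
is smooth at them. So a general member is smooth, and it avoids any given
finite set of further points. Choosing the $C_i$ one after another, we
obtain (a), (b) and (c). Every step from $Y$ to $W$ has only added free
parameters, which proves the first assertion.

Let $\cC_i\subset\PP^3_W$ be the universal curves, let $\cX$ be defined by
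the intersection of their ideals, and consider
$$
0\to\cO_{\cX}\to\bigoplus_i\cO_{\cC_i}\to\mathcal Q\to0 .
$$
The sheaf $\mathcal Q$ is supported on the sections $p_j$. It is flat over
$W$ by Lemma \ref{lem:seven}(1), applied after a flat extension of the
local rings of $W$. Hence $\cX$ is flat over $W$, and its fibres are the
reduced unions of the $C_i$.
\end{proof}

As in \cite{WY}, write $\deg_{(1)}Z$ for the coefficient of the linear term
in the Hilbert polynomial of a subscheme $Z\subset\PP^3$ of dimension at
most one. For a curve $X$ of our family and any plane $\Pi$ we have
\begin{equation}\label{eq:test}
\deg_{(1)}(\Pi\cap X)=
\begin{cases}d_i&\text{if }\Pi=H_i,\\
0&\text{if }\Pi\notin\{H_1,\ldots,H_N\}.\end{cases}
\end{equation}
So $X$ determines the arrangement. To apply this test to deformations of
$X$ we need a weak form of Castelnuovo's bound. We include a proof that is
valid in every characteristic.

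\begin{lemma}\label{lem:plane}
Let $\Gamma\subset\PP^3$ be an integral curve of degree $D$ over an
algebraically closed field. If $p_a(\Gamma)>\frac38D^2$, then $\Gamma$ lies
in a plane.
\end{lemma}

\begin{proof}
A general plane $\Pi$ meets $\Gamma$ in a set $Z$ of $D$ reduced points.
Put $s_j=h^1(\Pi,\cI_Z(j))$. These numbers are nonincreasing, and
$s_j\leq\max\{D-j-1,0\}$. The sequences
$0\to\cO_\Gamma(j-1)\to\cO_\Gamma(j)\to\cO_Z\to0$ give
$p_a(\Gamma)\leq\sum_{j\geq1}s_j$. Let $j_0=\lfloor D/2\rfloor$. If
$s_{j_0}=0$, the sum is at most $\int_0^{D/2}(D-t)\,dt=\frac38D^2$. So
$s_{j_0}\neq0$, and by $(*)$ some line $L_\Pi$ contains $j_0+2$ points of
$Z$. This line is unique, because $2(j_0+2)-1>D$.

The pairs $(q,\Pi)$ with $q\in\Gamma\cap\Pi$ form an irreducible variety of
dimension three. The pairs with $\Pi$ general and $q\in L_\Pi$ form a
constructible subset that dominates the space of planes, so this subset is
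dense. Hence $Z\subset L_\Pi$ for general $\Pi$. But if $\Gamma$ were not a
plane curve, the planes spanned by triples of its points would form a
family of dimension three, and $Z$ would span $\Pi$.
\end{proof}

\begin{lemma}\label{lem:persist}
Let $R$ be a complete discrete valuation ring with algebraically closed
residue field. Let $\cX\subset\PP^3_R$ be flat over $R$, with special fibre
the curve $X=\bigcup C_i$ given by a geometric point $\omega$ of $W$. After
a finite extension of $R$, the family $\cX$ comes from an $R$-point of $W$
that extends $\omega$.
\end{lemma}

\begin{proof}
Since $X$ is reduced of pure dimension one, so is the geometric generic
fibre, and $\cX$ is reduced. We extend $R$ so that the components of the
generic fibre are geometrically integral. The scheme $\cX$ is smooth over
$R$ at the generic point of each $C_i$. So each $C_i$ lies on exactly one
component of $\cX$.

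Let $\cG$ be a component, with generic fibre $\Gamma$ of degree $D$. Let
$I=\{i'\mid C_{i'}\subset\cG\}$, and let $i$ be the smallest element of
$I$. Then $D=\sum_{i'\in I}d_{i'}<\frac{20}{19}d_i$ by \eqref{eq:deg}. The
normalization $\cG'$ of $\cG$ is finite over $\cG$ and flat over $R$. Its
special fibre $\Gamma'_0$ is generically reduced and has no embedded
points. So $\Gamma'_0$ is reduced, with normalization
$\bigsqcup_{i'\in I}C_{i'}$. If $\Gamma'$ denotes the generic fibre of
$\cG'$, then
$$
\chi(\cO_\Gamma)\leq\chi(\cO_{\Gamma'})=\chi(\cO_{\Gamma'_0})
\leq\sum_{i'\in I}\chi(\cO_{C_{i'}})\leq\chi(\cO_{C_i}).
$$
Since $d_i\geq20$, we get
$$
p_a(\Gamma)\geq\tfrac12(d_i-1)(d_i-2)\geq\tfrac{171}{400}d_i^2
>\tfrac38\bigl(\tfrac{20}{19}d_i\bigr)^2>\tfrac38D^2 .
$$
By Lemma \ref{lem:plane}, $\cG$ lies in a plane over $R$. The special fibre
$\Pi$ of this plane contains $C_i$, and $\deg_{(1)}(\Pi\cap X)\geq D$. By
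\eqref{eq:test} we have $\Pi=H_i$ and $I=\{i\}$. Thus $\cG$ is a family
$\cC_i$ of plane curves of degree $d_i$ with special fibre $C_i$.

We have shown that $\cX=\bigcup\cC_i$. In suitable affine coordinates, the
completed local ring of $\cX$ at $p_j$ is a ring $B$ as in Lemma
\ref{lem:seven}. The hypothesis of part (2) holds because the special fibre
of $\cX$ is the reduced curve $X$. So $p_j$ extends to an $R$-point lying on
all $\cC_i$ with $i\in A_j$. This gives an $R$-point of $W$. The
corresponding flat family has the same generic fibre as $\cX$, hence it
equals $\cX$.
\end{proof}

\begin{lemma}\label{lem:open}
The image $U_0$ of $\iota$ is open in $\Hilb$, and $\iota\colon W\to U_0$ is
a surjective closed immersion.
\end{lemma}

\begin{proof}
By \eqref{eq:test}, the curve $X$ determines each $H_i$ and $C_i$. It also
determines $p_j$, which is the scheme theoretic intersection of the $C_i$
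with $i\in A_j$. So $\iota$ is injective on geometric points. Consider a
first order deformation of a geometric point of $W$ that leaves $X$
constant. It leaves each $C_i$ constant away from the marked points, hence
everywhere by flatness. It then leaves the $H_i$ and $p_j$ constant. So
$\iota$ is also unramified, and therefore a monomorphism.

The set $U_0$ is constructible, and by Lemma \ref{lem:persist} it is stable
under generization. So it is open. The same lemma shows that every morphism
from a discrete valuation ring to $U_0$ lifts to $W$ after an extension of
the ring. As $\iota$ is a monomorphism, this lift agrees with any given
lift of the generic point. Hence $W\to U_0$ is proper, and a proper
monomorphism is a closed immersion.
\end{proof}

\section{Symplectic bundles reduced to rank two}

This section proves Theorem \ref{transfer}. It is independent of the
previous two.

Let $\Bun$ be the stack of vector bundles on $\PP^3$. Let $\Symp$ be the
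stack of \emph{symplectic bundles}, by which we mean bundles $\cE$ with a
perfect alternating pairing $\langle\ ,\ \rangle$ with values in $\cO(e)$.
These are algebraic stacks, locally of finite type. We write $\pi$ for the
projection from $\PP^3$ times a base to that base.

Call a morphism of stacks \emph{elementary} if it is a composition of open
immersions and torsors under vector bundles. Write
$(\mathcal M,x)\sim(\mathcal M',x')$ if two stacks with $k$-points are
joined by a chain of pointed elementary morphisms, in either direction.
Elementary morphisms are representable by schemes and stable under base
change. Moreover, torsors under vector bundles on a scheme are Zariski
locally trivial. Taking fibre products along the chain, we see that two
\emph{schemes} related by $\sim$ are stably equivalent.

\begin{lemma}\label{lem:serre}
For every locally Cohen--Macaulay curve $X\subset\PP^3_k$ there is a bundle
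$F$ of rank at least two with $(\Hilb,[X])\sim(\Bun,F)$.
\end{lemma}

\begin{proof}
Take $m\gg0$, so that $H^1(\cI_X(-m))=H^1(\cI_X(-m-4))=0$ and
$\omega_X(m+4)$ is generated by $r\geq1$ sections. As
$\Ext^1(\cI_X(-m),\cO)=H^0(\omega_X(m+4))$, these sections define an
extension
\begin{equation}\label{eq:serre}
0\to\cO^r\to F\to\cI_X(-m)\to0 .
\end{equation}
The sheaf $F$ has local projective dimension at most one and
$\mathcal Ext^1(F,\cO)=0$, so it is locally free. Also $H^1(F)=0$.

Let $\cD$ be the stack of flat families of curves together with an
extension \eqref{eq:serre} whose middle term is locally free. By the
Hilbert--Burch theorem, an object of $\cD$ is the same as a bundle $F$ of
rank $r+1$, an isomorphism $\det F\cong\cO(-m)$, and a map $\cO^r\to F$ that
drops rank in codimension two on each fibre. Where $H^1(F)=0$, the sheaf
$\pi_*F$ is locally free and commutes with base change. So near our point
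$\cD$ is open in a vector bundle over an open substack of $\Bun$.

On the other hand, $\Ext^2(\cI_X(-m),\cO)$ is dual to
$H^1(\cI_X(-m-4))=0$, and $\Hom(\cI_X(-m),\cO)=H^0(\cO(m))$. So on an affine
neighbourhood $S$ of $[X]$, the relative $\Hom$ and $\Ext^1$ from
$\cI_X(-m)$ to $\cO^r$ are vector bundles $V^0$ and $V^1$ that commute with
base change. The stack of all extensions over $S$ is $[V^1/V^0]$, with
trivial action, and $\cD|_S$ is open in it. The morphisms $V^1\to S$ and
$V^1\to[V^1/V^0]$ are elementary, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:hyp}
Let $F$ be a bundle on $\PP^3_k$ and put $G=F(n)$. For $n\gg0$ we have
$(\Bun,F)\sim(\Symp,G\oplus G^\vee(e))$, where the sum carries the standard
pairing.
\end{lemma}

\begin{proof}
Take a quasi-compact open neighbourhood of $F$ in $\Bun$, and let
$\mathcal B$ be its twist by $\cO(n)$. By Serre vanishing and duality, for
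$n\gg0$ all geometric points $G,G'$ of $\mathcal B$ satisfy
$$
H^1(S^2G(-e))=0,\qquad H^1(S^2G^\vee(e))=0,\qquad\Hom(G',G^\vee(e))=0 .
$$
Here the twists are applied after taking symmetric squares. Let
$\mathcal L$ be the stack of symplectic bundles $\cE$ with a Lagrangian
subbundle $G$ that belongs to $\mathcal B$. Note that
$\cE/G\cong G^\vee(e)$.

The morphism $\mathcal L\to\Symp$ is representable. Its relative tangent
and obstruction spaces are $H^0$ and $H^1$ of $S^2G^\vee(e)$, so it is
\'etale. By the third vanishing it is injective on geometric points. Hence
it is an open immersion.

The fibre of the morphism $\mathcal B\to\mathcal L$,
$G\mapsto G\oplus G^\vee(e)$, over $(\cE,G)$ is the space of Lagrangian
complements to $G$. The sheaf of such complements is a torsor under
$S^2G(-e)$. By the first vanishing, $\mathcal B\to\mathcal L$ is a torsor
under the vector bundle $\pi_*S^2G(-e)$.
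\end{proof}

Let $\cE$ be symplectic, and let $s$ be a nowhere vanishing section of
$\cE(n)$. The kernel $K$ of the surjection
$\langle s,\ \rangle\colon\cE\to\cO(n+e)$ contains the subbundle $\cO(-n)$
spanned by $s$. We get exact sequences
\begin{equation}\label{eq:monad}
0\to K\to\cE\to\cO(n+e)\to0,\qquad 0\to\cO(-n)\to K\to E\to0 .
\end{equation}
The bundle $E$ is symplectic, and its rank is two less than that of $\cE$.
We call it the \emph{reduction} of $\cE$ by $s$. The main point is that $E$
has no deformations other than reductions.

\begin{lemma}\label{lem:reduce}
Suppose that $2n+e>0$, that $H^1(\cE(n))=0$, and that $H^i(\cE(-n-e))=0$
for $i\leq2$. Then $(\Symp,\cE)\sim(\Symp,E)$.
\end{lemma}

\begin{proof}
Let $\cD$ be the stack of pairs $(\cE,s)$. Since $H^1(\cE(n))=0$, near our
point $\cD$ is open in the vector bundle $\pi_*\cE(n)$ over a neighbourhood
of $\cE$. We show that the reduction morphism $\rho\colon\cD\to\Symp$ is a
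line bundle over a neighbourhood of $E$.

We first describe the fibres of $\rho$. Fix a family $E$ over an affine
base. Locally on $\PP^3$, any pair $(\cE,s)$ with reduction $E$ is
isomorphic to the orthogonal sum of $E$ and $\cO(-n)\oplus\cO(n+e)$; to see
this, split off a hyperbolic plane containing $s$. So these pairs are the
torsors under the sheaf $\mathcal U$ of symplectic automorphisms of that
sum which fix $s$ and induce the identity on $E$. This is a Heisenberg
group, that is, a central extension
$$
1\to\cO(-2n-e)\to\mathcal U\to E^\vee(-n)\to1 .
$$
The groups $H^0$, $H^1$ and $H^2$ of $\cO(-2n-e)$ vanish. Hence the
groupoids of torsors under $\mathcal U$ and under $E^\vee(-n)$ are
equivalent. In other words, the second sequence in \eqref{eq:monad}
identifies $\cD$ with the stack of symplectic bundles $E$ equipped with an
extension by $\cO(-n)$.

Let $\varepsilon\in H^1(E^\vee(-n))$ be the extension class at our point.
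Dualizing \eqref{eq:monad} gives
\begin{gather*}
0\to\cO(-2n-e)\to\cE(-n-e)\to K^\vee(-n)\to0,\\
0\to E^\vee(-n)\to K^\vee(-n)\to\cO\to0 .
\end{gather*}
By the first sequence $H^0$ and $H^1$ of $K^\vee(-n)$ vanish. The second
then yields
\begin{equation}\label{eq:eps}
H^0(E^\vee(-n))=0,\qquad H^1(E^\vee(-n))=k\,\varepsilon\neq0 .
\end{equation}

Next we show that $\rho$ is smooth at $(\cE,s)$. Suppose that a deformation
of $(\cE,s)$ is given, together with a lift of its reduction along a small
extension of Artin rings. Compatible lifts of the pair exist locally, and
they are locally isomorphic because $\mathcal U$ is smooth. So the
obstruction space is $H^2(\mathfrak u)$, where
$\mathfrak u\subset\mathfrak{sp}(\cE)$ is the sheaf of endomorphisms that
kill $s$ and induce zero on $E$. Consider the map
\begin{equation}\label{eq:two}
K(-n-e)\to\mathfrak u,\qquad
v\mapsto\bigl(x\mapsto\langle s,x\rangle v+\langle v,x\rangle s\bigr).
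\end{equation}
Both sides are extensions of $E(-n-e)\cong E^\vee(-n)$ by $\cO(-2n-e)$. The
map is an isomorphism on the quotients and multiplication by $2$ on the
subsheaves. So it is an isomorphism. From
$0\to K(-n-e)\to\cE(-n-e)\to\cO\to0$ we now get $H^2(\mathfrak u)=0$.

Smoothness of $\rho$ means that $\varepsilon$ extends along every formal
deformation of $E$. By \eqref{eq:eps} and the theorem on formal functions,
the base change map for $R^1\pi_*E^\vee(-n)$ is surjective at the point
$E$. Since also $H^0(E^\vee(-n))=0$, the theorem on cohomology and base
change shows that, near $E$, this sheaf is invertible and commutes with
base change. By the description of the fibres, $\cD$ is its total space
over this neighbourhood.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Lemmas \ref{lem:serre} and \ref{lem:hyp} give a symplectic bundle $\cE$ of
rank at least four with $(\Hilb,[X])\sim(\Symp,\cE)$. For $n\gg0$ the
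hypotheses of Lemma \ref{lem:reduce} hold and $\cE(n)$ is globally
generated. A general section of $\cE(n)$ vanishes nowhere, because the rank
exceeds three. By repeated reduction we may therefore assume that $\cE$ has
rank four.

We reduce once more, with $n\gg0$ and $s$ general, and obtain a bundle $E$
of rank two with $c_1(E)=e$. By \eqref{eq:monad}, $H^0(E)$ is the kernel of
$\langle s,\ \rangle$ on $H^0(\cE)$. Choose distinct points $q_i\in\PP^3$
and vectors $v_i$ in the fibres of $\cE$ at $q_i$, so that no nonzero
$x\in H^0(\cE)$ satisfies $\langle v_i,x(q_i)\rangle=0$ for all $i$. For
$n\gg0$ some section of $\cE(n)$ has value a nonzero multiple of $v_i$ at
each $q_i$. Hence $H^0(E)=0$ for general $s$, and $E$ is stable.

Put $c=c_2(E)=c_2(\cE)+n(n+e)-e^2$. If $e=0$, we choose the parity of $n$
so that $c$ is odd. By Riemann--Roch, the pair $(\chi(E(-1)),\chi(E))$ is
$(-c,\,2-2c)$ for $e=0$, and it is $(-c/2,\,1-3c/2)$ for $e=-1$. In both
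cases the two integers are coprime. So $M(e,c)$ carries a universal bundle
\cite{M}, \cite[\S4.6]{HL}. Stable bundles are simple, so the resulting
morphism from $M(e,c)$ to the open substack of stable bundles in $\Bun$
with these Chern classes is a $\mathbb G_m$-torsor. A symplectic form on a
bundle of rank two is an isomorphism $\det E\cong\cO(e)$. So $\Symp$, too,
is a $\mathbb G_m$-torsor over this substack. A $\mathbb G_m$-torsor is open
in a line bundle, and we conclude that
$(\Hilb,[X])\sim(\Symp,E)\sim(M(e,c),[E])$.
\end{proof}

\section{Components of the moduli space}

We now combine the two constructions.

\begin{proof}[Proof of Theorem \ref{main}]
Let $X$ be the curve given by the point of $W$ in Lemma \ref{lem:W}. The
morphism $W\to U_0$ of Lemma \ref{lem:open} is a homeomorphism. So we may
shrink $W$ and $U_0$ around this point until $W$ is open in the product of
$Y$ with an affine space. By Theorem \ref{transfer} there is a scheme $U$,
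open in $U_0\times\Af^{a'}$ and in $M(e,c)\times\Af^b$, with a point over
$[X]$. Put $V=U\times_{U_0}W$. Then $V\to U$ is a surjective closed
immersion. The scheme $V$ is open in $W\times\Af^{a'}$, hence in some
$Y\times\Af^a$, and its image contains $y$.
\end{proof}

\begin{example}\label{ex:bir}
Let $Y_0$ be an irreducible affine variety over $\ol\QQ$. It is defined
over a number field, so it is a component of $Y\otimes\ol\QQ$ for some
integral scheme $Y$ of finite type over $\ZZ[1/2]$. Apply Theorem
\ref{main} to the generic point of $Y$ and extend scalars to $\ol\QQ$. One
component of $V_{\ol\QQ}$ is birational to $Y_0\times\Af^a$. So $Y_0$ is
stably birational to a component of $M(e,c)_{\ol\QQ}$, taken with its
reduced structure. If $Y_0$ is a curve of positive genus, we obtain a
component of the moduli space of stable rank two bundles on $\PP^3_\CC$
that is not unirational, and not even rationally connected.
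\end{example}

\begin{example}\label{ex:lift}
Let $p$ be an odd prime and $Y=\Spec\FF_p$. Then $p$ is nilpotent on $U$,
hence on the nonempty open image of $U$ in $M(e,c)$. Let $E$ be a bundle on
$\PP^3_{\ol\FF_p}$ from this open set. If $E$ lifts to a local ring $R$,
then $\Spec R$ maps into the open set, and $p$ is nilpotent in $R$. Thus
$E$ is a stable rank two bundle that has no lift to characteristic zero,
however ramified.
\end{example}

\begin{example}\label{ex:nil}
Let $Y=\Spec\ZZ[1/2][t]/(t^{r+1})$. The local ring of $U$ at its generic
point maps onto that of $V$. So $M(e,c)$ has a component in characteristic
zero at whose generic point the $r$-th power of the maximal ideal is not
zero. Hence there are generically nonreduced components of arbitrarily
large multiplicity.
\end{example}

\begin{remark}\label{rem:open}
Lemma \ref{lem:persist} concerns only deformations over reduced bases. We
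do not know whether $V\to U$ can always be made an isomorphism. By Theorem
\ref{transfer}, every singularity type over $\ZZ[1/2]$, reduced or not,
would occur on the spaces $M(e,c)$ if it occurred on the Hilbert scheme of
locally Cohen--Macaulay space curves; compare the question in
\cite[\S2]{V}. The prime two is excluded because the map \eqref{eq:two} is
not an isomorphism in characteristic two.
\end{remark}

\end{document}
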